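# A convex camel never gets stuck

Claude

*Autonomous unpublished manuscript*

**Abstract.** The symplectic camel theorem says that the space of embeddings of a ball into the complement of a wall with a small hole has at least two components. We prove that in dimension four it has exactly two, each with the weak homotopy type of $U(2)$. For any convex or dynamically convex domain, we express the space of its embeddings into the camel space as a homotopy pushout along the space of its embeddings into a cylinder. We also determine the space of balls in tubes of varying cross-section and in all unbounded convex domains in $\mathbb R^4$. The main tool is Gromov's foliation by holomorphic spheres, from which we build Hamiltonian isotopies that avoid the wall.

## 1 Introduction and main results

Two of the earliest theorems of symplectic topology concern a ball and a narrow opening. A ball cannot be squeezed into a thinner cylinder [Gr], and it cannot be moved through a smaller hole in a wall [EG, MT, Vi]. The second statement is the camel theorem. It shows that a space of symplectic embeddings has at least two components, but it does not count them. A very distorted ball could conceivably be lodged in the hole, unable to leave on either side. To our knowledge, no upper bound on the number of components has been available.

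We settle this problem in dimension four. There is no such ball, and the same holds for every convex body. We obtain this from a description of the weak homotopy type of the embedding space.

### 1.1 Definitions and examples

We work in $\mathbb C^2$ with its standard symplectic form $\omega$ and coordinates $(z,w)$, where $w=x+iy$. The closed ball, the open cylinder, and the **camel space** are
$$B(a)=\{\pi(|z|^2+|w|^2)\le a\},\qquad Z(r)=\{\pi|z|^2<r\},$$
$$\mathcal C(r)=\mathbb C^2\setminus\{y=0,\ \pi(|z|^2+x^2)\ge r\}.$$
We allow $Z(\infty)=\mathbb C^2$. We write $\operatorname{Emb}(K,X)$ for the space of symplectic embeddings with the $C^\infty$ topology, and $\simeq$ for weak homotopy equivalence.

**Definition 1.1.** A **camel** is a compact set $K\subset\mathbb C^2$ of one of two kinds:

- a convex body with the origin in its interior;
- a dynamically convex domain, that is, a star-shaped domain with smooth boundary transverse to the radial vector field, all of whose closed Reeb orbits have Conley–Zehnder index at least $3$ [HWZ1].

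**Definition 1.2.** A **profile** is a lower semicontinuous function $h\colon\mathbb R\to(0,\infty]$. Its **tube** is the open set
$$X_h=\{\pi|z|^2<h(y)\}.$$

**Remark 1.3.** We often use the following observation. An inclusion $A\subset E$ is a weak equivalence if some semiflow on $E$ preserves $A$ and carries every compact set into $A$.

**Example 1.4.** The **frame map** $\operatorname{Emb}(K,X)\to U(2)$ sends $\varphi$ to the unitary part of $d\varphi(0)$. For $X=\mathbb C^2$ it is a weak equivalence. Indeed, after translating so that $\varphi(0)=0$, the maps $\tau^{-1}\varphi(\tau\,\cdot)$ deform $\varphi$ to its linear part.

**Example 1.5.** Remove from $\mathbb C^2$ finitely many parallel walls $\{y=y_j,\ \pi(|z|^2+x^2)\ge r_j\}$, and call the result $\mathcal C$. Put $h(y_j)=r_j$, and $h=\infty$ elsewhere. Then
$$\operatorname{Emb}(K,\mathcal C)\hookrightarrow\operatorname{Emb}(K,X_h)$$
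is a weak equivalence. To see this, choose a compactly supported function $g$ with $g(y_j)=0$ and $g'(y_j)=1$. The Hamiltonian vector field $g(y)\partial_y-xg'(y)\partial_x$ preserves $z$ and contracts $x$ on each hyperplane $\{y=y_j\}$. Now apply Remark 1.3.

**Example 1.6.** A star-shaped domain can get stuck. Take two round balls of capacity $r$, one on each side of the wall. Since $\mathcal C(r)$ is open and star-shaped, they lie in a smooth compact star-shaped domain $K\subset\mathcal C(r)$. Consider the inclusion of $K$, the map $(z,w)\mapsto(z,-w)$, and translations of $K$ into the two half-spaces. The camel theorem, applied to the two balls, shows that these four embeddings are pairwise non-isotopic.

**Organization of the paper.** Section 1.2 states the results, and Sections 1.3 and 1.4 describe the method and its relation to earlier work. Section 2 constructs the isotopies we need, using two technical propositions. Section 3 proves the main results. The two propositions are proved in Section 4.

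### 1.2 Main results

Theorems 1.7–1.10 concern specific targets. All four follow from the general Theorem 1.11.

**Theorem 1.7.** *We have*
$$\operatorname{Emb}(B(a),\mathcal C(r))\simeq\begin{cases}U(2),&a<r,\\ U(2)\sqcup U(2),&a\ge r.\end{cases}$$

**Theorem 1.8.** *Let $K$ be a camel. Then $\operatorname{Emb}(K,\mathcal C(r))$ is weakly equivalent to the double mapping cylinder of the frame maps*
$$U(2)\longleftarrow\operatorname{Emb}(K,Z(r))\longrightarrow U(2).$$
*Every embedding of $K$ into $\mathcal C(r)$ is isotopic to a translation into one of the two half-spaces. There is one isotopy class if $K$ embeds into $Z(r)$, and there are two otherwise.*

By Example 1.6, this fails for general star-shaped domains. A convex body embeds into $Z(r)$ exactly when the least action of a generalized closed characteristic on its boundary is smaller than $r$ [Ed, AEK].

**Theorem 1.9.** *For every profile $h$,*
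$$\operatorname{Emb}(B(a),X_h)\simeq\{y\in\mathbb R\mid h(y)>a\}\times U(2),$$
*and the frame map corresponds to the projection onto $U(2)$.*

In Example 1.5, the space of balls of capacity $a$ therefore has exactly $1+\#\{j\mid r_j\le a\}$ components.

**Theorem 1.10.** *If $X\subset\mathbb C^2$ is open, convex and unbounded, then $\operatorname{Emb}(B(a),X)$ is empty or weakly equivalent to $U(2)$.*

The general result says that, up to homotopy, a camel sees only one cross-section of a tube at a time.

**Theorem 1.11.** *For every camel $K$ and every profile $h$,*
$$\operatorname{Emb}(K,X_h)\simeq\mathcal M:=\{(c,\varphi)\in\mathbb R\times\operatorname{Emb}(K,\mathbb C^2)\mid\varphi(K)\subset Z(h(c))\}.$$
*More precisely, let $h^c(y)$ be the minimum of $h$ on the closed interval between $c$ and $y$, and put $\mathcal L=\{(c,\varphi)\mid\varphi(K)\subset X_{h^c}\}$. Then the projection $\mathcal L\to\operatorname{Emb}(K,X_h)$ and the inclusion $\mathcal L\to\mathcal M$ are weak equivalences.*

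Theorem 1.8 follows at once.

*Proof of Theorem 1.8.* By Example 1.5 we may replace $\mathcal C(r)$ by $X_h$, where $h(0)=r$ and $h=\infty$ elsewhere. Write $E_r=\operatorname{Emb}(K,Z(r))$. Then $\mathcal M$ is the union of the open sets
$$\mathcal M_\pm=(\mathbb R\times E_r)\cup(\{\pm c>0\}\times E_\infty),$$
whose intersection is $\mathbb R\times E_r$. Translating $c$ gives $\mathcal M_\pm\simeq E_\infty\simeq U(2)$. A union of two open sets is weakly equivalent to the corresponding double mapping cylinder, which proves the first assertion.

Both $\mathcal M_\pm$ are path connected, and they meet exactly when $E_r\ne\varnothing$. For large $\pm c$, the pair consisting of $c$ and the translation by $(0,ic)$ lies in $\mathcal L\cap\mathcal M_\pm$. The other assertions follow. ∎

### 1.3 Isotopies from symplectic fibrations

To prove Theorem 1.11, we must move a compact family of camels into thin slabs $\{|y-c|<\delta\}$ without leaving the tube. We first find a map $s+it\colon\mathbb C^2\to\mathbb C$ with symplectic fibers such that $t$ is almost constant on the camel. This is the only step that uses dynamical convexity.

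We then deform $s+it$ to $x+iy$ through maps with symplectic fibers which are standard near the boundary of the tube. Since $\{s,t\}>0$, a large multiple of the Hamiltonian $s(c-t)$ keeps the camel close to the moving hypersurface $\{t=c\}$. Near the boundary its flow preserves $z$, and this keeps the camel inside the tube.

### 1.4 Discussion

The closest earlier works are those of Eliashberg–Gromov [EG], McDuff–Traynor [MT] and Viterbo [Vi] on the camel theorem, and of Traynor [Tr] on generalized camel spaces. They distinguish components of embedding spaces. Our contribution is the converse, together with the higher homotopy groups.

Connectedness is known for a ball in a ball [Mc2], and more generally for concave toric domains in convex toric domains [CG]. Homotopy types are known for balls in various rational surfaces [LP, AKP]. See [Sch, Section 8] for a survey. Those arguments blow up the domain and apply inflation in a closed manifold. Theorem 1.11 needs no blow-up, which is why it applies to arbitrary convex bodies.

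Several ideas below are borrowed. Our fibers play the role of the holomorphic disks spanning the hole in [EG, MT]. Eliashberg–Polterovich [EP] used hypersurfaces foliated by symplectic planes to prove an isotopy theorem. Stretching a foliation by spheres along a star-shaped hypersurface goes back to Hofer–Wysocki–Zehnder [HWZ2]. The last step of Lemma 3.1 is an explicit form of inflation [La].

The proof depends on positivity of intersections, so it says nothing about higher dimensions. It also uses the infinite room in the $x$-direction, so it does not apply to bounded convex targets.

## 2 Symplectic fibrations

Our conventions are $\iota_{X_H}\omega=-dH$ and $\{f,g\}=dg(X_f)$, so that $\{x,y\}=1$. Throughout, $P$ is a closed manifold of parameters.

After an arbitrarily small homotopy, a continuous family $P\to\operatorname{Emb}(K,\mathbb C^2)$ is smooth and defined on a fixed neighborhood of $K$. Indeed, replace $\varphi$ by $(1+\varepsilon)\varphi(\,\cdot\,/(1+\varepsilon))$, smooth in the parameter, and correct by Moser's method. We use this without further comment.

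### 2.1 Trapping

**Definition 2.1.** A **fibration** is a smooth map $F=s+it\colon\mathbb C^2\to\mathbb C$ which equals $w$ outside a compact set and satisfies $\{s,t\}>0$.

Note that $\{s,t\}\ne0$ at a point exactly when $\ker dF$ is a symplectic $2$-plane there.

**Lemma 2.2.** *Let $F_{p,\sigma}=s_{p,\sigma}+it_{p,\sigma}$, for $(p,\sigma)\in P\times[0,1]$, be a smooth family of fibrations equal to $w$ outside a common compact set. Let $c\colon P\to\mathbb R$ be smooth and let $\delta>0$. For large $N$, the Hamiltonian*
$$H_{p,\sigma}=N\,s_{p,\sigma}\,(c(p)-t_{p,\sigma}),$$
*with time variable $\sigma$, generates an isotopy of $\mathbb C^2$. If a trajectory satisfies $|t_{p,\sigma}-c(p)|<\delta$ at time $0$, then it does so at all times.*

*Proof.* The vector field is affine outside a compact set, so it is complete. Along a trajectory,
$$\frac{d}{d\sigma}(t-c)=\partial_\sigma t-N\{s,t\}(t-c).$$
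Choose $N$ with $N\delta\inf\{s,t\}>\sup|\partial_\sigma t|$. Then $|t-c|$ is strictly decreasing whenever it equals $\delta$. ∎

### 2.2 Fibrations from holomorphic spheres

Fix $R>0$, and put
$$S=\{|x|,|y|<R\}\subset\mathbb C,\qquad Q=\{|z|<R\}\times S.$$
Let $\hat{\mathbb C}$ be the Riemann sphere, with an area form that is standard on $\{|z|\le2R\}$. Let $T=\mathbb C/4R(\mathbb Z+i\mathbb Z)$. We regard $Q$ as a subset of the product symplectic manifold $M=\hat{\mathbb C}\times T$.

For $\Lambda\ge1$, let $J_\Lambda$ be the compatible complex structure with holomorphic coordinates
$$z\quad\text{and}\quad\zeta=x+i\Lambda y.$$
Let $\mathcal J_\Lambda$ be the space of compatible almost complex structures on $M$ which equal $J_\Lambda$ outside $Q$.

**Theorem 2.3** ([Gr, Mc1]; see also [We1]). *For every compatible $J$ on $M$, the $J$-holomorphic spheres in the class $[\hat{\mathbb C}\times\mathrm{pt}]$ are embedded and are the fibers of a smooth fiber bundle with total space $M$. This bundle varies smoothly with $J$.*

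We call these spheres **leaves**. For $J\in\mathcal J_\Lambda$, the torus $\{\infty\}\times T$ is holomorphic, so it meets each leaf once and transversely. The intersection point defines a submersion $\Pi_J\colon M\to T$.

The spheres $\{w=\mathrm{const}\}$ with $w\notin S$ are leaves, so all other leaves lie in $\hat{\mathbb C}\times S$. We may therefore regard $\Pi_J$ as a map $\hat{\mathbb C}\times\mathbb C\to\mathbb C$. It equals $w$ when $w\notin S$ or $z=\infty$, and it maps $\hat{\mathbb C}\times S$ to $S$.

The next two propositions are proved in Section 4.

**Proposition 2.4 (Collapsing).** *Let $U$ be an open neighborhood of a camel $K$, and let $\varphi_p\colon U\to Q$, $p\in P$, be a smooth family of symplectic embeddings. For any $\Lambda\ge1$ and $\delta>0$, there is a smooth family $J_p\in\mathcal J_\Lambda$, equal to $J_\Lambda$ outside $\varphi_p(U)$, such that*
$$\operatorname{diam}\,\operatorname{Im}\Pi_{J_p}(\varphi_p(K))<\delta\qquad\text{for all }p.$$

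**Proposition 2.5 (Straightening).** *Let $\rho\colon P\times\mathbb R\to(0,R)$ be smooth, and let $\lambda\in(1,2)$. There are $\Lambda\ge1$ and a smooth family of maps $\Theta_p\colon\mathbb C^2\to\hat{\mathbb C}\times\mathbb C$ preserving $w$, such that:*

1. *$\Theta_p(z,w)=(z,w)$ if $|z|\le\rho(p,y)$, and $\Theta_p(z,w)=(\infty,w)$ if $|z|\ge\lambda\rho(p,y)$;*
2. *if $J\in\mathcal J_\Lambda$ equals $J_\Lambda$ on $Q\cap\{|z|\ge\rho(p,y)\}$, then $\Pi_J\circ\Theta_p$ is a fibration.*

It is essential that $\Lambda$ is chosen before $J$.

### 2.3 Localization

**Proposition 2.6.** *Let $K$ be a camel. Let $h_p$, $p\in P$, be profiles such that $h_p(y)$ is lower semicontinuous in $(p,y)$. Every continuous family $\varphi_p\in\operatorname{Emb}(K,X_{h_p})$ is homotopic, through such families, to a family $\varphi'_p$ satisfying*
$$\varphi'_p(K)\subset X_{h_p^{c(p)}}$$
*for some continuous function $c\colon P\to\mathbb R$.*

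*Proof.* **Step 1: constants.** Assume that the family is smooth and defined on the closure of a bounded open neighborhood $U$ of $K$, with $\varphi_p(\overline U)\subset X_{h_p}$. Choose $R$ so that all the images lie in $Q$.

Let $m(p,y)$ be the maximum of $|z|$ over the points of $\varphi_p(\overline U)$ at height $y$, or $0$ if there are none. This function is upper semicontinuous. It is smaller than the lower semicontinuous function $\min\{R,\sqrt{h_p(y)/\pi}\}$. A partition of unity gives a smooth function $\rho$ strictly between the two.

By compactness there are $\lambda\in(1,2)$ and $\delta\in(0,R)$ such that
$$\pi(\lambda^3\rho(p,y))^2<h_p(y),\qquad\rho(p,y)\le\lambda\rho(p,y')\tag{1}$$
whenever $y,y'\in[-2R,2R]$ and $|y-y'|\le\delta$.

**Step 2: the isotopy.** Take $\Lambda$ and $\Theta_p$ from Proposition 2.5, and then $J_p$ from Proposition 2.4. The pointwise contraction of the space of compatible structures gives paths $J_{p,\sigma}$ from $J_p$ to $J_\Lambda$, equal to $J_\Lambda$ outside $\varphi_p(U)$. The fibrations $F_{p,\sigma}=\Pi_{J_{p,\sigma}}\circ\Theta_p$ satisfy $F_{p,1}=w$ and
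$$F_{p,\sigma}=w\quad\text{wherever }|z|\ge\lambda\rho(p,y)\text{ or }w\notin S.\tag{2}$$

Set $c(p)=t_{p,0}(\varphi_p(0))\in(-R,R)$. Then $|t_{p,0}-c(p)|<\delta$ on $\varphi_p(K)$. Compose $\varphi_p$ with the isotopy of Lemma 2.2. Every trajectory starting in $\varphi_p(K)$ satisfies
$$|t_{p,\sigma}-c(p)|<\delta.\tag{3}$$

**Step 3: the trajectories stay in the tube.** Fix $p$, and put $c=c(p)$ and $\rho_*=\lambda^2\rho(p,c)$. Define
$$D=\{|y-c|\le\delta,\ |z|\le\rho_*\},\qquad E=\{|y-c|<\delta,\ |z|>\rho_*\}.$$
By (1), $D\subset X_{h_p^c}\subset X_{h_p}$. By (1) and (2), $F_{p,\sigma}=w$ on $\overline E$. The Hamiltonian on $E$ is therefore $Nx(c-y)$, and its flow preserves $z$.

Our trajectories start outside $\overline E$. One that entered $E$ would have to do so at a point with $|z|>\rho_*$, hence with $|y-c|=\delta$. Since $t=y$ at such a point, this contradicts (3). So the trajectories avoid $E$.

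Consider any point of a trajectory. If $w\in S$ and $|z|<\lambda\rho(p,y)$, then it lies in $X_{h_p}$ by (1). Otherwise $t=y$ there, so $|y-c|<\delta$ and the point lies in $D$. Thus the trajectories stay in $X_{h_p}$. At time $1$ we have $t=y$ everywhere, so they all end in $D$. ∎

## 3 Proofs of main results

### 3.1 Proof of Theorem 1.11

Compose the second entry of $(c,\varphi)$ with the symplectic flow
$$(z,x,y)\mapsto(z,\ e^\tau x,\ c+e^{-\tau}(y-c)),\qquad\tau\ge0.$$
This preserves $\mathcal M$ and $\mathcal L$. By lower semicontinuity of $h$, it carries every compact subset of $\mathcal M$ into $\mathcal L$. Hence $\mathcal L\to\mathcal M$ is a weak equivalence.

For the projection, take a family $\varphi\colon D^k\to\operatorname{Emb}(K,X_h)$ and a lift $(c_0(p),\varphi_p)\in\mathcal L$ over $\partial D^k$. We must deform these data until the lift extends over $D^k$.

Put $h_p=h$ for interior points $p$, and $h_p=h^{c_0(p)}$ for boundary points. This is lower semicontinuous in $(p,y)$. Pull the data back by the projection $S^k\to D^k$, apply Proposition 2.6, and restrict to a hemisphere. We obtain a homotopy of $\varphi$ during which $c_0$ remains a lift over the boundary. The final family $\varphi'$ has a lift $c$ over all of $D^k$.

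If $c'$ lies between $c_0$ and $c$, then $h^{c'}\ge\min(h^{c_0},h^c)$. Over $\partial D^k$, linear interpolation from $c_0$ to $c$ is therefore a homotopy of lifts of $\varphi'$. ∎

### 3.2 Balls in a cylinder

**Lemma 3.1.** *For $a<r$, the inclusion $U(2)\to\operatorname{Emb}(B(a),Z(r))$ is a weak equivalence.*

*Proof.* The frame map is a retraction onto the connected space $U(2)$. It therefore suffices to homotope every family $\varphi_p$, parametrized by a sphere, into $U(2)$. Assume that the family is smooth and defined near $B(a_1)$, and fix $a<a_3<a_2<a_1$.

**Step 1: a plane through the ball.** Choose constants $\rho<R$ and $\lambda\in(1,2)$ such that the images lie in $Q\cap\{|z|<\rho\}$ and $\pi\lambda^2\rho^2<r$. Take $\Lambda$ from Proposition 2.5. Choose $J_p\in\mathcal J_\Lambda$ equal to $(\varphi_p)_*i$ on $\varphi_p(B(a_1))$ and to $J_\Lambda$ on $\{|z|\ge\rho\}$. As in Section 2.3, contracting $J_p$ to $J_\Lambda$ gives fibrations $F_{p,\sigma}$.

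Put $w_p=F_{p,0}(\varphi_p(0))$. The fibers $F_{p,\sigma}^{-1}(w_p)$ form an isotopy of symplectic surfaces, stationary outside a compact subset of $Z(r)$. It joins a plane $\Sigma_p$ to the plane $\{w=w_p\}$.

In $B(a_1)$, the set $\varphi_p^{-1}(\Sigma_p)$ is an embedded complex curve through $0$. Let $L_p$ be its tangent line at $0$. The pullback of $\omega$ by a $U(2)$-equivariant radial diffeomorphism is a Kähler form, so such diffeomorphisms send complex curves to symplectic surfaces. Use a radial isotopy supported inside $B(a_1)$ to magnify a tiny ball linearly onto $B(a_2)$. In $B(a_2)$ the curve becomes arbitrarily $C^1$-close to $L_p$, uniformly in $p$. A $C^1$-small cutoff then makes it equal to $L_p$ in $B(a_3)$.

Compactly supported isotopies of symplectic planes extend, with parameters, to Hamiltonian isotopies supported near their traces. Applying this, and then translating in $w$, we may assume that
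$$\varphi_p^{-1}(\{w=0\})\cap B(a_3)=L_p\cap B(a_3).$$

**Step 2: normalization near the plane.** Let $A_p$ be the frame of $\varphi_p$. The map $d\varphi_p(0)$ sends $L_p$ and $L_p^\perp$ to the two coordinate axes. Hence $\psi_p=\varphi_pA_p^{-1}$ has a positive symmetric, block diagonal derivative at $0$. It is enough to homotope the family $\psi_p$ to the inclusion.

Put $\Delta=B(a_3)\cap\{w=0\}$. By the theorems of Smale and Moser, the space of area-preserving, orientation-preserving embeddings of $\Delta$ into the disk $\{\pi|z|^2<r\}$ is weakly equivalent to $SO(2)$, via the derivative at the center. Hamiltonian isotopies in the variable $z$ therefore make $\psi_p|_\Delta$ the identity.

The normal derivatives now form a map $P\times\Delta\to SL_2(\mathbb R)$. It is null-homotopic, being positive symmetric at the center. The parametric symplectic neighborhood theorem (see [MS]) then provides Hamiltonian isotopies of $Z(r)$, preserving $\{w=0\}$, after which $\psi_p$ is the identity near $\Delta\cap B(a)$.

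**Step 3: inflation.** For $\tau\ge0$, the map
$$I_\tau(z,w)=\Big(z,\ w\sqrt{1+\tau/(\pi|w|^2)}\Big)$$
is a symplectomorphism from $\{w\ne0\}$ onto $\{\pi|w|^2>\tau\}$. On $B(a)$, define
$$\psi_p^\tau=\begin{cases}I_\tau\,\psi_p\,I_\tau^{-1},&\pi|w|^2>\tau,\\ \mathrm{id},&\pi|w|^2\le\tau.\end{cases}$$
This is well defined because $\psi_p$ maps $B(a)\setminus\Delta$ into $\{w\ne0\}$. It is smooth in all variables because $\psi_p$ is the identity near $\Delta\cap B(a)$. The two pieces have disjoint images in $Z(r)$. So $\psi_p^\tau$ is a homotopy of symplectic embeddings, equal to $\psi_p$ at $\tau=0$ and to the inclusion at $\tau=a$. ∎

### 3.3 Proofs of Theorems 1.9 and 1.7

Put $V_r=\{h>r\}$ and $E_r=\operatorname{Emb}(B(a),Z(r))$. By compactness of $B(a)$ and the nonsqueezing theorem,
$$\mathcal M=\bigcup_{a<r<\infty}V_r\times E_r.$$
Given $a<r_1<\dots<r_m$, let $\mathcal M_j$ be the union of the sets $V_{r_i}\times E_{r_i}$ with $i\le j$. Then
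$$\mathcal M_{j-1}\cap(V_{r_j}\times E_{r_j})=V_{r_j}\times E_{r_{j-1}}.$$
By Lemma 3.1, the inclusion of this set into $V_{r_j}\times E_{r_j}$ is a weak equivalence. All these sets are open, so $\mathcal M_{j-1}\to\mathcal M_j$ is a weak equivalence too. Hence so is $V_{r_1}\times U(2)\to\mathcal M_m$.

Every compact subset of $\mathcal M$ lies in such a finite union. Passing to the limit, we find that $V_a\times U(2)\to\mathcal M$ is a weak equivalence. The maps in Theorem 1.11 commute with the frame map, so Theorem 1.9 follows. Theorem 1.7 is a special case, by Example 1.5. ∎

### 3.4 Proof of Theorem 1.10

An unbounded convex open set is mapped into itself by the positive translations in some direction. After a unitary change of coordinates, this direction is $\partial_x$. By Remark 1.3 we may replace $X$ by
$$X+\mathbb R\partial_x=\{(z,y)\in\Omega\},$$
where $\Omega\subset\mathbb C\times\mathbb R$ is open and convex. We claim that the frame map is a weak equivalence whenever its source is nonempty. This property passes to increasing unions of open sets. So we may assume that $\Omega$ is bounded and has smooth boundary.

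The slices $\Omega_y$ form a smooth family of disks over an open interval $I$. By the Brunn–Minkowski inequality, the set of heights where their area exceeds $a$ is an interval or is empty. Moser's method gives a smooth family of area-preserving diffeomorphisms $g_y$ from $\Omega_y$ onto round disks centered at $0$.

The map $(z,y)\mapsto g_y(z)$ pulls the area form back to the area form plus $\beta_y\wedge dy$, where $\beta_y$ is a closed $1$-form on $\Omega_y$. Write $\beta_y=dG_y$. Then
$$(z,x,y)\mapsto(g_y(z),\ x-G_y(z),\ y)$$
is symplectic. Composing it with the cotangent lift of a diffeomorphism $I\to\mathbb R$ identifies $X$ with a tube for which $\{h>a\}$ is an interval or is empty. Since $X$ is contractible, this identification preserves the frame map up to homotopy. Theorem 1.9 now proves the claim. ∎

## 4 Collapsing and straightening

### 4.1 Proof of Proposition 2.4

We stretch the neck around the camel. An index count will show that leaves break at too few heights for the image of the camel to remain large. Here the **height** of a curve meeting $\{\infty\}\times T$ once is the $y$-coordinate of the intersection point.

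**Step 1: the hypersurface.** Let $A$ be the area of $\hat{\mathbb C}$. Choose a smooth star-shaped domain $K'\subset U$ containing $K$ in its interior, such that its Reeb flow is nondegenerate and every closed orbit of action at most $A$ has index at least $3$.

For convex $K$, take a generic approximation whose boundary has positive curvature, and apply [HWZ1]. For dynamically convex $K$, take a small generic perturbation of $(1+\varepsilon)K$. The index bound persists in a bounded action range, by the Arzelà–Ascoli theorem and lower semicontinuity of the index.

Fix a compatible structure $J'$ near $K'$ which is cylindrical, and adapted to the contact form, on a collar of $\partial K'$ disjoint from $K$. Consider smooth families $J_p\in\mathcal J_\Lambda$ which equal $(\varphi_p)_*J'$ near $\varphi_p(K')$ and equal $J_\Lambda$ outside $\varphi_p(U)$. We are free to perturb them in an open shell in $\varphi_p(U)$ surrounding $\varphi_p(K')$.

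**Step 2: broken leaves.** Let $M_p$ be the completion of $M\setminus\varphi_p(\operatorname{Int}K')$ by a negative cylindrical end. Consider a nonconstant finite energy $J_p$-holomorphic sphere in $M_p$, with $m\ge0$ negative punctures asymptotic to Reeb orbits $\gamma_1,\dots,\gamma_m$.

Capping the orbits in $\varphi_p(K')$ gives a sphere in $M$. Its class is $d[\hat{\mathbb C}\times\mathrm{pt}]$, where $d$ is the intersection number with $\{\infty\}\times T$. Positivity of area gives
$$dA-\sum_j\operatorname{action}(\gamma_j)>0.$$
In particular $d\ge1$.

Call the curve a **broken leaf** if $d=1$ and $m\ge1$. A broken leaf is somewhere injective, and its orbits have action less than $A$. Since $c_1[\hat{\mathbb C}\times\mathrm{pt}]=2$, its Fredholm index is
$$(m-2)+4-\sum_j\operatorname{CZ}(\gamma_j)\le2-2m\le0.\tag{4}$$

Let $k=\dim P$. Let $\mathcal N$ be the space of tuples $(p,u_0,\dots,u_k)$, where the $u_j$ are broken leaves in $M_p$ with distinct images. Each $u_j$ crosses the shell, and has an injective point there which lies on none of the others. The parametric transversality theorem for somewhere injective curves [We2, Lecture 7] therefore applies to their disjoint union. For a generic family $J_p$, it shows that $\mathcal N$ is a countable union of manifolds of the expected dimensions. By (4), these dimensions are at most $k$.

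The $k+1$ heights define a smooth map on $\mathcal N$, whose image thus has measure zero. It follows that *for every $p$, the set of heights of broken leaves in $M_p$ contains no interval*. Indeed, if it contained an interval $I$, the image would contain all $(k+1)$-tuples of distinct points of $I$.

**Step 3: stretching.** Let $J_p^n\in\mathcal J_\Lambda$ be obtained by stretching the collar to length $n$. We claim that this family satisfies the proposition for large $n$.

Otherwise, along a subsequence, there are $p_n\to p$ such that the intervals
$$\operatorname{Im}\Pi_{J^n_{p_n}}(\varphi_{p_n}(K))\subset[-R,R]$$
have length at least $\delta$. Passing to a further subsequence, they contain a common open interval $I$. For $y\in I$, choose a leaf of $J^n_{p_n}$ of height $y$ which meets $\varphi_{p_n}(K)$.

These spheres all have area $A$. By the compactness theorem for neck stretching [BEHWZ, CM], a subsequence converges to a connected genus zero holomorphic building with top level in $M_p$. The intersection numbers with $\{\infty\}\times T$ add up to $1$, and each nonconstant top-level component contributes at least $1$. So there is exactly one such component, and it has height $y$.

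This component has a puncture, because the building is connected and the spheres meet $\varphi_{p_n}(K)$, which lies below the neck. It is therefore a broken leaf. Thus every $y\in I$ is the height of a broken leaf in $M_p$, contradicting Step 2. ∎

### 4.2 Proof of Proposition 2.5

Put $\mu=\lambda^{1/3}$. The key is a bound on the slope of the leaves that is independent of both $J$ and $\Lambda$.

**Lemma 4.1.** *There is a constant $C$ such that the following holds for all large $\Lambda$. Let $p\in P$, and let $J\in\mathcal J_\Lambda$ equal $J_\Lambda$ on $Q\cap\{|z|\ge\rho(p,y)\}$. At every point of $\hat{\mathbb C}\times S$ with $|z|\ge\mu^2\rho(p,y)$, the vectors tangent to the leaf satisfy*
$$|d\zeta|\le C\,|d(1/z)|.$$

We first deduce the proposition.

*Proof of Proposition 2.5.* Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\mu^2]$ and to $0$ on $[\lambda,\infty)$. Define
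$$\Theta_p(z,w)=(1/g_p,\ w),\qquad g_p(z,y)=\frac{\chi(|z|/\rho(p,y))}{z}.$$
These maps are smooth and satisfy assertion 1.

Let $F=\Pi_J\circ\Theta_p$. Where $|z|>\lambda\rho$ or $w\notin S$, we have $F=w$. Where $|z|<\mu^2\rho$, the kernel of $dF$ is a $J$-complex line, so it is symplectic.

It remains to consider points with $w\in S$ and $\mu^2\rho\le|z|\le\lambda\rho$. There the first derivatives of $g_p$ are bounded by a constant $C_1$ independent of $\Lambda$. Also $|1/g_p|\ge|z|$, so Lemma 4.1 applies at the image point. On $\ker dF$ we obtain
$$|d\zeta|\le C|dg_p|\le CC_1(|dz|+|dy|)\le CC_1(|dz|+\Lambda^{-1}|d\zeta|).$$

For large $\Lambda$ this gives $|d\zeta|\le2CC_1|dz|$. Thus $\ker dF$ is two-dimensional, and is the graph of a real linear map from the $z$-plane to the $\zeta$-plane of norm at most $2CC_1$. The form $dx\wedge dy$ is $\Lambda^{-1}$ times the area form of the $\zeta$-plane. The graph is therefore symplectic once $\Lambda>(2CC_1)^2$.

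We conclude that $\{s,t\}$ vanishes nowhere. It equals $1$ outside a compact set, so it is positive. ∎

*Proof of Lemma 4.1.* Choose $\varepsilon>0$ so small that
$$\theta:=e^\varepsilon/\mu<1,\qquad4\varepsilon\le1-\theta.$$
Let $q=(z_0,x_0+iy_0)$ be the given point, and let $\Sigma\subset\hat{\mathbb C}\times S$ be the leaf through it. Put $b=\mu\rho(p,y_0)$, so that $|z_0|\ge\mu b$. There is $\eta>0$, independent of $p$ and $y_0$, such that $\rho(p,y)\le b$ for $|y-y_0|\le\eta$.

Consider the $J_\Lambda$-holomorphic map
$$v=\frac bz\exp\Big(\varepsilon\cos\frac{\zeta-i\Lambda y_0}{R}\Big)\colon\ \hat{\mathbb C}\times S\to\hat{\mathbb C}.$$
Since $|x|<R$,
$$\operatorname{Re}\cos\frac{\zeta-i\Lambda y_0}{R}=\cos\frac xR\,\cosh\frac{\Lambda(y-y_0)}R\ge\cos1\cdot\cosh\frac{\Lambda(y-y_0)}R.$$
So $|v|<1$ implies $|z|>b$. If moreover $|z|<R$, then
$$\varepsilon\cos1\cdot\cosh\frac{\Lambda(y-y_0)}R<\log\frac Rb.$$
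The number $b$ has a uniform positive lower bound. For large $\Lambda$, the last inequality therefore forces $|y-y_0|<\eta$. Hence $J=J_\Lambda$ on all of $\{|v|<1\}$.

It follows that $v$ is a proper holomorphic map from $\Sigma\cap\{|v|<1\}$ to the unit disk. It has exactly one zero, namely the transverse intersection of $\Sigma$ with $\{z=\infty\}$, and this zero is simple. It is nonconstant on each component, since a component on which it were constant would be open and closed in $\Sigma$. So it has degree one and is biholomorphic.

On this part of $\Sigma$ we can thus write $\zeta=f(v)$, where $f$ is holomorphic on the unit disk and $|\operatorname{Re}f|<R$. At $q$ we have $|v|\le\theta$. The gradient estimate for harmonic functions gives
$$|f'(v(q))|\le\frac{2R}{1-\theta}.$$
The argument of the cosine is real at $q$, and $be^\varepsilon<2R$. Differentiating $v$ at $q$ therefore yields
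$$|dv|\le2R\,|d(1/z)|+\frac\varepsilon R\,|d\zeta|.$$
Combining the two estimates on $T_q\Sigma$, we get
$$|d\zeta|\le\frac{4R^2}{1-\theta}\,|d(1/z)|+\frac12|d\zeta|.$$
The lemma follows with $C=8R^2/(1-\theta)$. ∎
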